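\documentclass[11pt]{amsart}
\usepackage{amssymb,enumerate}

\newcommand{\g}{\mathfrak g}
\newcommand{\gk}{\mathfrak k}
\newcommand{\p}{\mathfrak p}
\newcommand{\ga}{\mathfrak a}
\newcommand{\gz}{\mathfrak z}
\newcommand{\C}{\mathbb C}
\newcommand{\Nil}{\mathcal N}
\newcommand{\Refl}{\mathcal R}
\newcommand{\Diff}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cM}{\mathcal M}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\lct}{\operatorname{lct}}
\newcommand{\codim}{\operatorname{codim}}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\newtheorem{lem}{Lemma}[section]
\newtheorem{teo}[lem]{Theorem}
\newtheorem{prp}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{oss}[lem]{Remark}

\title{Orbital integrals and the nilpotent cone of a symmetric space}
\author{Claude}
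\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}
Let $\sigma$ be a nontrivial involution of a simply connected complex semisimple group $G$, let $K$ be its group of fixed points, and let $\g=\gk\oplus\p$ be the decomposition of the Lie algebra into eigenspaces.

The purpose of this paper is to determine how singular the fibers of the quotient map $\pi:\p\to\p/\!/K$ are, and how large the integrals along them can be.

For the adjoint representation both questions have classical answers. The fibers are normal by Kostant \cite{Ko} and have rational singularities by Hesselink \cite{Hes}. Their jet schemes are irreducible by Musta\c t\u a, Eisenbud and Frenkel \cite{M1}. Normalized orbital integrals are bounded by Harish-Chandra \cite{HC1,HC2}. A general link between rational singularities and such bounds was found by Aizenbud and Avni \cite{AA}.

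For a general involution Kostant and Rallis \cite{KR} proved that the nilpotent cone $\Nil=\pi^{-1}(0)$ is a reduced complete intersection, but each of the statements above can fail. The components and generic singularities of $\Nil$ were studied by Sekiguchi \cite{Se1}; for symmetric matrices see also \cite{JPS}. Rader and Rallis \cite{RR} extended part of Harish-Chandra's theory to symmetric spaces, and estimates for particular pairs have been proved for use in relative trace formulas, for instance by Zhang \cite{Zh}. To our knowledge neither the correct general form of Harish-Chandra's bound nor the list of the involutions for which Hesselink's theorem holds has been determined.

We answer both questions in terms of the characters of the restricted Weyl group $W$. Let $\ell$ be its rank, let $m_s$ be the total multiplicity of the positive restricted roots attached to a reflection $s$, and let $\rho(x)$ be the spectral radius of $x\in\p$. Our first result (Theorem \ref{teo:main}) is that $\rho^{-2z}$ is locally integrable on $\p$ exactly when $z$ is smaller than
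$$
\lambda=\ell+\min_{\tau}\Big\{b_\tau+\frac12\sum_s m_s\Big(1+\frac{\tau(s)}{\tau(1)}\Big)\Big\}.
$$
Here $\tau$ runs over the irreducible characters of $W$, and $b_\tau$ is the first degree in which $\tau$ occurs in the symmetric algebra of the reflection representation.

From this we obtain, for every involution and every local field of characteristic zero, a bound for orbital integrals by a power of the discriminant times a power of its logarithm. The exponent of the discriminant is explicit and is optimal over large enough fields (Theorem \ref{teo:orb}). We then show that $\Nil$ has rational singularities if and only if all the $m_s$ are at least $2$, and that it is log canonical if and only if the reflections with $m_s=1$ commute (Theorems \ref{teo:rat} and \ref{teo:lc}). The corresponding results for $G/K$ follow (Theorem \ref{teo:group}).

Our inductions on slices are a form of Harish-Chandra descent, as used for symmetric spaces in \cite{Se2,RR,AG}. By themselves they express $\lambda$ as a minimum over nilpotent orbits. To compute this minimum we identify it with an extreme weight of a spherical Cherednik algebra. Here we rely on the description of radial parts by Bellamy, Levasseur, Nevins and Stafford \cite{BLNS}, which continues \cite{LS}. The identification is in the spirit of the relation between log canonical thresholds and $b$-functions \cite[\S 10]{Kol}, and it uses no classification of nilpotent orbits.

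\section{Preliminaries}
Here we fix the notation and collect what we need about slices and invariant differential operators.

\subsection{Restricted roots and the quotient map}
Let $\ga\subset\p$ be a Cartan subspace, $\ell$ its dimension, $\Sigma$ the restricted root system and $m_\alpha$ the multiplicity of $\alpha\in\Sigma$. Let $\Refl$ be the set of reflections in $W$ and set $N=|\Refl|$. For $s\in\Refl$ let $\alpha_s$ be the corresponding indivisible positive root and put $m_s=m_{\alpha_s}+m_{2\alpha_s}$, with $m_{2\alpha_s}=0$ if $2\alpha_s\notin\Sigma$. The multiplicities are listed in \cite[Ch.~X, Table VI]{Hel}.

\begin{teo}[Kostant and Rallis \cite{KR}]\label{teo:KR}\hfill
\begin{enumerate}[\indent i)]
\item Restriction identifies $\C[\p]^K$ with $\C[\ga]^W$. This is a polynomial ring in homogeneous elements $f_1,\dots,f_\ell$, and $\pi=(f_1,\dots,f_\ell)$ is flat.
\item The semisimple parts of the elements of a fiber of $\pi$ form a single $K$ orbit, which meets $\ga$.
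\item The scheme $\Nil=\pi^{-1}(0)$ is reduced, consists of the nilpotent elements of $\p$ and has finitely many $K$ orbits.
\end{enumerate}
\end{teo}

In particular $\pi$ is smooth along the open orbits of $\Nil$, and their union is dense in $\Nil$. We set $d_i=\deg f_i$ and
$$d=d_1+\dots+d_\ell=\ell+N.$$
The \emph{discriminant} $D=\prod_{s\in\Refl}\alpha_s^2$ has degree $2N$. We regard it as a function on $\ga/W$ and on $\p$.

For an irreducible character $\tau$ of $W$ let $b_\tau$ be the least $j$ such that $\tau$ occurs in $S^j\ga$, and put
\begin{equation}\label{eq:mu}
\mu(\tau)=\ell+b_\tau+\frac12\sum_{s\in\Refl}m_s\Big(1+\frac{\tau(s)}{\tau(1)}\Big).
\end{equation}
Notice that $\mu(\sgn)=d$.

\subsection{Slices}
Let $a\in\p$ be semisimple. Write its centralizer as $\gz\oplus\g'$, with $\gz$ central and $\g'$ semisimple, and set $\p'=\p\cap\g'$. Objects attached to $\g'$ will carry a prime. If $a\in\ga$, then $\Sigma'$ consists of the roots vanishing on $a$, with the same multiplicities, and $W'$ is the stabilizer of $a$. When $W'\neq1$ we call $\p'$ a \emph{descendant} of $\p$. Thus the descendants correspond to the nontrivial parabolic subgroups of $W$, and $\p$ is one of them.

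\begin{lem}\label{lem:descent}
Define $\psi:K\times(\gz\cap\p)\times\p'\to\p$ by $\psi(k,v,y)=k(a+v+y)$.
\begin{enumerate}[\indent i)]
\item $\psi$ is smooth along $K\times\{0\}\times\Nil'$.
\item $\pi\psi(k,v,y)=\beta(v,\pi'(y))$, where $\beta$ is \'etale at the origin. Moreover $D\circ\beta$ is the product of $D'$ and a function which does not vanish at the origin.
\item $\psi$ induces a smooth surjection $K\times\Nil'\to\pi^{-1}(\pi(a))$.
\end{enumerate}
\end{lem}
\begin{proof}
For $y\in\Nil'$ the map $\operatorname{ad}(a+y)$ is invertible on $[a,\g]$. So it sends $\gk\cap[a,\g]$ onto $\p\cap[a,\g]$, and i) follows. For ii) we may assume $a\in\ga$. Then $\beta$ is the translation by $a$ followed by $\ga/W'\to\ga/W$, and the claim is clear. Finally iii) follows from i), ii) and Theorem \ref{teo:KR}.
\end{proof}

Now take $e\in\Nil$ and complete it to an $\mathfrak{sl}_2$ triple $(e,h,e^-)$ with $h\in\gk$ and $e^-\in\p$. For $e=0$ take the zero triple. Let $S=e+\p^{e^-}$, where $\p^{e^-}$ is the centralizer of $e^-$ in $\p$. The action
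$$t*y=t^2\operatorname{Ad}(t^{-h})\,y$$
of the multiplicative group on $\p$ fixes $e$ and preserves $S$. In suitable linear coordinates $y_j$ on $S$, centered at $e$, it has weights $w_j\geq2$, and $f_i$ has weight $2d_i$. We put
$$\lambda(e)=\frac12\sum_jw_j.$$
This sum of weights already appears in \cite{Se2}.

\begin{lem}\label{lem:slice}
The map $K\times S\to\p$ is smooth. If $y\in S\cap\Nil$ and $y\neq e$, then $\dim Ky>\dim Ke$. If there is no such $y$, then $Ke$ is open in $\Nil$.
\end{lem}
\begin{proof}
Since $\p=[\gk,e]\oplus\p^{e^-}$, the map is smooth along $K\times\{e\}$. It is then smooth everywhere, because $*$ contracts $S$ to $e$. It follows that $Ky\cap S$ has dimension $\dim Ky-\dim Ke$. Nilpotent orbits are stable under dilations, so this intersection contains the curve $t*y$. The last claim holds because smooth maps are open.
\end{proof}

\subsection{Radial parts}
For $v\in\ga$ consider the Dunkl operator
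$$T_v=\partial_v+\sum_{s\in\Refl}\frac{m_s}{2}\,\frac{\alpha_s(v)}{\alpha_s}(1-s).$$
These operators commute. Together with $W$ and $\C[\ga]$ they generate the rational Cherednik algebra $\cH$, and multiplication gives an isomorphism $S\ga\otimes\C W\otimes\C[\ga]\simeq\cH$ (see \cite{EG}). Let $\varepsilon\in\C W$ be the averaging idempotent. The spherical subalgebra $\cA=\varepsilon\cH\varepsilon$ acts faithfully on $\C[\ga]^W$ by differential operators.

Let $\Diff$ be the algebra of differential operators on $\p$ with polynomial coefficients. The \emph{radial part} $\rad(P)$ of $P\in\Diff^K$ is its restriction to $\C[\p]^K=\C[\ga]^W$.

\begin{teo}[Bellamy, Levasseur, Nevins and Stafford \cite{BLNS}]\label{teo:rad}
For every involution, $\rad(\Diff^K)=\cA$.
\end{teo}

We denote by $E$ the Euler vector field, both on $\p$ and on $\ga$. The second is the radial part of the first. Choose dual bases $x_i$ of $\ga^*$ and $v_i$ of $\ga$. From
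$$\sum_i x_iT_{v_i}=E+\sum_s\frac{m_s}2(1-s),\qquad \sum_i[T_{v_i},x_i]=\ell+\sum_s m_s\,s$$
we get the following identity in $\cH$:
\begin{equation}\label{eq:euler}
E=\sum_iT_{v_i}x_i-\ell-\sum_s\frac{m_s}2(1+s).
\end{equation}
Let $V_\tau$ be the $W$ module with character $\tau$, let $\ga^*$ act on it by zero, and define the left $\cA$ modules
$$M(\tau)=\varepsilon\big(\cH\otimes_{\C[\ga]\rtimes W}V_\tau\big),\qquad Q=\cA\Big/\sum_i\cA f_i.$$

\begin{lem}\label{lem:weights}\hfill
\begin{enumerate}[\indent i)]
\item $E$ is diagonalizable on $M(\tau)$, with eigenvalues in $-\mu(\tau)-\mathbb Z_{\geq0}$. The eigenspace of $-\mu(\tau)$ is nonzero and is killed by the $f_i$. For $\tau=\sgn$ it is a line.
\item $Q$ has a finite filtration whose quotients are the modules $M(\tau)$, each occurring $\tau(1)$ times.
\end{enumerate}
\end{lem}
\begin{proof}
We have $M(\tau)=(S\ga\otimes V_\tau)^W$ and $[E,T_v]=-T_v$. By \eqref{eq:euler}, $E$ acts on $S^j\ga\otimes V_\tau$ by the scalar $b_\tau-j-\mu(\tau)$. Since $V_\tau$ is self dual, the first invariants appear for $j=b_\tau$. They are killed by $f_i$, which raises eigenvalues by $d_i$. The sign character occurs once in $S^N\ga$. This proves i).

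Let $R$ be the coinvariant algebra $\C[\ga]/(f_1,\dots,f_\ell)$. Since $\cH\varepsilon=\cH\otimes_{\C[\ga]\rtimes W}\C[\ga]$, we have $Q=\varepsilon(\cH\otimes_{\C[\ga]\rtimes W}R)$. As a $W$ module $R$ is the regular representation, and its grading gives a filtration whose quotients are killed by $\ga^*$. As $\cH$ is free over $\C[\ga]\rtimes W$, we obtain ii).
\end{proof}

\section{The threshold of the nilpotent cone}
Fix a common multiple $n$ of the $d_i$ and set
$$\rho=\Big(\sum_i|f_i|^{2n/d_i}\Big)^{1/2n}.$$
This function is homogeneous of degree one and lies between two constant multiples of the spectral radius. Let $\lambda$ be the supremum of the real numbers $z$ such that $\rho^{-2z}$ is locally integrable on $\p$. In terms of log canonical thresholds,
\begin{equation}\label{eq:lct}
\lambda=n\cdot\lct\big(f_1^{n/d_1},\dots,f_\ell^{n/d_\ell}\big).
\end{equation}
The main result of this section is the following.

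\begin{teo}\label{teo:main}
We have
$$\lambda=\min_{e\in\Nil}\lambda(e)=\min_\tau\mu(\tau),$$
and $\rho^{-2\lambda}$ is not locally integrable.
\end{teo}

We begin with the first equality. The two inequalities which make up the second one use the two inclusions in Theorem \ref{teo:rad}.

\subsection{Integration on a slice}
Let $B$ be the closed unit polydisc in the slice $S$ at $e$, and let $C=B\smallsetminus(\frac12*B)$. The sets $2^{-j}*C$ partition $B\smallsetminus\{e\}$, so by homogeneity
\begin{equation}\label{eq:series}
\int_B\rho^{-2z}=\Big(\sum_{j\geq0}2^{-4j(\lambda(e)-z)}\Big)\int_C\rho^{-2z}.
\end{equation}
The map $K\times S\to\p$ is a submersion and $\rho$ is invariant. Hence $\rho^{-2z}$ is integrable near a point of $S$ on $\p$ if and only if it is so on $S$. Pushing forward a suitable smooth density of compact support, we also find a nonnegative $\phi\in C_c^\infty(\p)$ such that
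\begin{equation}\label{eq:test}
\int_\p\phi\,\rho^{-2z}\geq\int_B\rho^{-2z}\qquad\text{for all real }z.
\end{equation}

\begin{lem}\label{lem:min}
The function $\rho^{-2z}$ is locally integrable if and only if $z<\lambda(e)$ for all $e\in\Nil$.
\end{lem}
\begin{proof}
The condition is necessary by \eqref{eq:series}. Assume it holds. There is nothing to check outside $\Nil$, and at $e\in\Nil$ we use descending induction on $\dim Ke$. By Lemma \ref{lem:slice} the function is integrable near each point of the compact set $\overline C$, which does not contain $e$. So \eqref{eq:series} is finite.
\end{proof}

\subsection{From characters to nilpotent orbits}

\begin{prp}\label{prp:upper}
For every $\tau$ there is $e\in\Nil$ with $\lambda(e)\leq\mu(\tau)$.
\end{prp}
\begin{proof}
Write $\mu=\mu(\tau)$. Let $J$ be the left ideal of $\Diff$ generated by the vector fields of $\gk$, the $f_i$ and $E+\mu$. We claim that $J\neq\Diff$. Otherwise, projecting onto the $K$ invariants, we get
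$$1=P+\sum_iP_if_i+P_0(E+\mu)$$
with $P\in(\Diff\gk)^K$ and $P_0,\dots,P_\ell\in\Diff^K$. Clearly $\rad(P)=0$. By Theorem \ref{teo:rad} the algebra $\Diff^K$ acts on $M(\tau)$, and by Lemma \ref{lem:weights} the right hand side kills a nonzero vector. This proves the claim.

Thus $\cM=\Diff/J$ is a nonzero $K$ equivariant module, generated by the invariant class $u$ of $1$. Its support equals the support of $u$ and is a union of orbits in $\Nil$. Let $Ke$ be one of them of maximal dimension, and let $S$ be the slice at $e$.

Consider the restriction $\cM_S=\C[S]\otimes_{\C[\p]}\cM$, which is a module over the differential operators on $S$, and let $\bar u$ be the image of $u$. By equivariance the pull back of $u$ under the flat map $K\times S\to\p$ is $1\otimes\bar u$. Since $e$ lies in the support of $u$, we deduce $\bar u\neq0$. By Lemma \ref{lem:slice} the support of $\bar u$ is the point $e$.

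The vector field $\xi$ generating the action $*$ is the difference of $2E$ and a vector field of $\gk$, so $\xi u=-2\mu u$. It is tangent to $S$, where it equals $\xi_S=\sum w_jy_j\partial_j$. Hence $\xi_S\bar u=-2\mu\bar u$. Choose a monomial $q$ in the $y_j$, of maximal weight $w\geq0$, such that $q\bar u\neq0$. Then $q\bar u$ is killed by every $y_j$, and so
$$(w-2\mu)\,q\bar u=\xi_S(q\bar u)=\sum_jw_j(\partial_jy_j-1)\,q\bar u=-2\lambda(e)\,q\bar u.$$
We conclude that $\mu=\lambda(e)+w/2$.
\end{proof}

\subsection{Proof of Theorem \ref{teo:main}}
The distribution $\rho^{2z}$ is holomorphic in $z$ for $\operatorname{Re}z>-\lambda$. Since $\rho^{2n}$ is a nonnegative real polynomial, it extends meromorphically to $\C$ by \cite{At}. By Lemma \ref{lem:min}, \eqref{eq:series} and \eqref{eq:test} it has a pole at $z=-\lambda$. Let $r\geq1$ be the order of this pole.

\begin{lem}\label{lem:pole}
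The generalized eigenspace of $E$ in $Q$ for the eigenvalue $-\lambda$ has dimension at least $r$.
\end{lem}
\begin{proof}
Let $\Diff$ act on distributions by holomorphic differential operators, and write the polar part of $\rho^{2z}$ as $\sum_{j=1}^r\Theta_j(z+\lambda)^{-j}$.

Since $|f_i|\leq\rho^{d_i}$, the distribution $f_i\rho^{2z}$ is holomorphic near $-\lambda$. So $f_i\Theta_1=0$.

Let $P\in\Diff^K$ have zero radial part. It kills the polynomials in the $f_i$ and commutes with the $\bar f_i$. By Taylor's formula it kills every sufficiently differentiable function of the $f_i$ and $\bar f_i$. This applies to $\rho^{2z}$ when $\operatorname{Re}z$ is large, so $P\Theta_1=0$ by analytic continuation. By Theorem \ref{teo:rad} it follows that $\Diff^K\Theta_1$ is a quotient of $Q$.

Finally $E\rho^{2z}=z\rho^{2z}$. Hence $(E+\lambda)\Theta_j=\Theta_{j+1}$, where $\Theta_{r+1}=0$. So $\Theta_1,\dots,\Theta_r$ are linearly independent generalized eigenvectors in this quotient. By Lemma \ref{lem:weights}, $Q$ is the sum of its generalized eigenspaces, and the claim follows.
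\end{proof}

In particular $-\lambda$ is an eigenvalue of $E$ on $Q$. By Lemma \ref{lem:weights} we get $\lambda\geq\mu(\tau)$ for some $\tau$. Together with Lemma \ref{lem:min} and Proposition \ref{prp:upper} this proves Theorem \ref{teo:main}.\hfill$\Box$

\begin{cor}
The log canonical threshold of $D$ on $\p$ is the minimum of $\lambda'/2N'$ over the descendants of $\p$.
\end{cor}
\begin{proof}
Use induction on the rank. Lemma \ref{lem:descent} takes care of the points which are not nilpotent. At a nilpotent point, \eqref{eq:series} holds with $|D|^{-2z}$ in place of $\rho^{-2z}$ and $\lambda(e)-2Nz$ in place of $\lambda(e)-z$. We conclude as in Lemma \ref{lem:min}.
\end{proof}

\subsection{The value of the minimum}
We always have $\lambda\leq\mu(\sgn)=d$. To study equality we use Lusztig's invariant $a_\tau$ (see \cite[Ch.~4 and 5]{Lus} or \cite[\S\S 6.5 and 9.4]{GP}). It is zero for the trivial character and positive for the others, and it satisfies
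\begin{equation}\label{eq:a}
a_\tau\leq b_\tau,\qquad a_{\tau\otimes\sgn}-a_\tau=\sum_{s\in\Refl}\frac{\tau(s)}{\tau(1)}.
\end{equation}
Set $\Refl_1=\{s\in\Refl: m_s=1\}$.

\begin{lem}\label{lem:mu}\hfill
\begin{enumerate}[\indent i)]
\item If $\Refl_1$ is empty, then $\mu(\tau)>d$ for all $\tau\neq\sgn$.
\item If the elements of $\Refl_1$ commute, then $\lambda'=d'$ for every descendant.
\item If they do not, then $\lambda'<d'$ for some descendant.
\end{enumerate}
\end{lem}
\begin{proof}
The number $\mu(\tau)$ is a nondecreasing function of the multiplicities. So in case i) formula \eqref{eq:a} gives
$$\mu(\tau)\geq\ell+N+b_\tau+a_{\tau\otimes\sgn}-a_\tau\geq d+a_{\tau\otimes\sgn}.$$

The hypothesis of ii) passes to descendants, so it is enough to show that $\mu(\tau)\geq d$. Both sides are additive over the factors of $W$. We may therefore assume that $W$ is irreducible and, by i), that $\Refl_1$ is not empty. As $\Refl_1$ is stable under conjugation, $W$ is the group of signed permutations of $\ell\geq1$ letters and $\Refl_1$ consists of the $\ell$ sign changes.

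The characters are indexed by pairs of partitions $(\nu,\kappa)$ with $|\nu|+|\kappa|=\ell$. Put $n(\nu)=\sum(i-1)\nu_i$ and let $\nu^t$ be the transpose of $\nu$. Then $b_\tau=2n(\nu)+2n(\kappa)+|\kappa|$. The sum of $\tau(s)/\tau(1)$ over $\Refl_1$ is $|\nu|-|\kappa|$, and the sum over the other $\ell(\ell-1)$ reflections is $2(n(\nu^t)-n(\nu)+n(\kappa^t)-n(\kappa))$ (see \cite{GP}). These last reflections have $m_s\geq2$, so
$$\mu(\tau)\geq\ell+\ell^2+2n(\nu^t)+2n(\kappa^t)\geq d.$$

For iii) take two elements of $\Refl_1$ which do not commute, and let $W'$ be the stabilizer of a generic point fixed by both. It is dihedral, with $N'=3$, $4$ or $6$. All its reflections have multiplicity one. Indeed for $N'=3,4$ each is conjugate to one of the two given ones, while in type $G_2$ the multiplicities are equal by \cite{Hel}. The reflection character has $b_\tau=1$ and vanishes on reflections. Hence $\lambda'\leq3+N'/2<2+N'=d'$.
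\end{proof}

\begin{prp}\label{prp:strict}
Assume that $\Refl_1$ is empty. If $e\in\Nil$ and $Ke$ is not open in $\Nil$, then $\lambda(e)>d$.
\end{prp}
\begin{proof}
We have $\lambda=d$. By Lemmas \ref{lem:weights}, \ref{lem:pole} and \ref{lem:mu} i), the pole of $\rho^{2z}$ at $-d$ is simple.

The function $\rho^{-2d}$ is not integrable near the origin of $\ga/W$, by homogeneity. The points where $\pi$ is smooth are dense in $\Nil$, so it is not integrable near any point of $\Nil$. By Lemma \ref{lem:slice} the interior of $C$ meets $\Nil$. Hence $\int_C\rho^{-2z}$ tends to infinity as $z$ increases to $d$. If $\lambda(e)=d$, then \eqref{eq:series} and \eqref{eq:test} show that $(d-z)\int\phi\,\rho^{-2z}$ tends to infinity too. This is impossible for a simple pole.
\end{proof}

\begin{oss}\label{oss:split}
Suppose that $\sigma$ is split, so that all the $m_s$ equal $1$. The numbers $a_\tau$ and $a_{\tau\otimes\sgn}$ are constant on Lusztig's families, and each family contains a character with $a_\tau=b_\tau$. So Theorem \ref{teo:main} and \eqref{eq:a} give
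$$\lambda=\ell+\frac N2+\frac12\min_\tau\,(a_\tau+a_{\tau\otimes\sgn}).$$
From the tables in \cite[Ch.~4]{Lus} we find
$$
\begin{array}{c|ccccc}
 &G_2&F_4&E_6&E_7&E_8\\ \hline
d&8&28&42&70&128\\
\lambda&6&20&31&99/2&84
\end{array}
$$
For traceless symmetric matrices of size $k$ the minimum is the least value of $n(\nu)+n(\nu^t)$ over the partitions $\nu$ of $k$. It is attained by filling the antidiagonals of the diagram in order. Thus $\lambda=k^2/4+O(k^{3/2})$, while $d=k^2/2+O(k)$.
\end{oss}

\section{Orbital integrals}
Let $F$ be a local field of characteristic zero. In this section $|\cdot|$ is its normalized absolute value, so $|t|=t\bar t$ for $F=\C$. We identify $\overline F$ with $\C$, fix an $F$ form of $(\g,\sigma)$, and take the $f_i$ and, after rescaling, $D$ to be defined over $F$.

By Lemma \ref{lem:descent} the map $\pi:\p(F)\to F^\ell$ is a submersion where $D\neq0$. There the Haar measures of the two vector spaces induce a measure on each fiber. For a compact set $U\subset\p(F)$ let $\Omega_U(c)$ be the measure of $U\cap\pi^{-1}(c)$. By the Weyl integration formula, $\Omega_U(\pi(x))$ is the stable orbital integral at $x$ of the characteristic function of $U$, normalized by the factor $\prod_s|\alpha_s(x)|^{m_s-1}$. For the adjoint representation this is Harish-Chandra's factor $|D|^{1/2}$. We set
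$$\eta=\max\frac{d'-\lambda'}{2N'},$$
the maximum being taken over the descendants of $\p$. Theorem \ref{teo:main} computes $\eta$ from the characters of the parabolic subgroups of $W$. We have $\eta\geq0$, and by Lemma \ref{lem:mu} equality holds if and only if the elements of $\Refl_1$ commute.

\begin{teo}\label{teo:orb}\hfill
\begin{enumerate}[\indent i)]
\item For every $U$ there are constants $A$ and $k$ such that, whenever $D(c)\neq0$,
$$\Omega_U(c)\leq A\,|D(c)|^{-\eta}\big(1+\big|\log|D(c)|\big|\big)^k.$$
\item After replacing $F$ by a suitable finite extension, i) is false for every exponent smaller than $\eta$.
\item If $\Refl_1$ is empty, then $\Omega_U$ is bounded for every $U$.
\end{enumerate}
\end{teo}
\begin{proof}
Put $L(c)=1+|\log|D(c)||$. Call a point \emph{good} if the estimate in i) holds for some neighborhood of it. This makes sense for any analytic map from a manifold to $F^\ell$ which is submersive where $D\neq0$. A submersion is locally a projection, so the notion is unchanged if we precompose with a submersion. By compactness it is enough to show that all points of $\p(F)$ are good.

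We use induction on the rank. Jordan decompositions and $\mathfrak{sl}_2$ triples of $F$ rational elements can be taken over $F$. So the points which are not nilpotent are good, by Lemma \ref{lem:descent} and the inequality $\eta'\leq\eta$.

For a nilpotent point $e$ we use descending induction on $\dim Ke$. By Lemma \ref{lem:slice} we may work on $S(F)$, and all its points other than $e$ are good. Fix $t\in F$ with $0<|t|<1$. Let $B$ be the unit polydisc in $S(F)$ and $C=B\smallsetminus(t*B)$. Then $\Omega_C\leq A|D|^{-\eta}L^k$ for some $A$ and $k$. Let $t$ act on $F^\ell$ with weights $2d_i$. It multiplies the measure of $S(F)$ by $|t|^{2\lambda(e)}$ and that of $F^\ell$ by $|t|^{2d}$. Therefore
\begin{equation}\label{eq:omega}
\Omega_B(c)=\sum_{j\geq0}|t|^{2j(\lambda(e)-d)}\,\Omega_C(t^{-j}c).
\end{equation}
We have $D(t^{-j}c)=t^{-4jN}D(c)$, and $D$ is bounded on $\pi(B)$. So there are $O(L(c))$ nonzero terms, and for them $L(t^{-j}c)=O(L(c))$. Each is at most a constant times
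$$|t|^{2j(\lambda(e)-d+2N\eta)}\,|D(c)|^{-\eta}L(c)^k.$$
The exponent of $|t|$ is nonnegative by the definition of $\eta$. Hence $e$ is good, with $k+1$ in place of $k$. This proves i).

The same induction proves iii). If $Ke$ is open in $\Nil$, then $\pi$ is a submersion at $e$. Otherwise $\lambda(e)>d$ by Proposition \ref{prp:strict}, and \eqref{eq:omega} is dominated by a convergent geometric series.

For ii) choose a descendant at which $\eta$ is attained and a nilpotent element $e$ in it with $\lambda(e)=\lambda'$. Enlarge $F$ so that $e$ and the semisimple element defining the descendant are rational. By Lemma \ref{lem:descent} we may assume that the descendant is $\p$. Choose $c$ with $D(c)\neq0$ and $\Omega_C(c)>0$. Then \eqref{eq:omega} gives
$$\Omega_B(t^jc)\geq|t|^{2j(\lambda-d)}\Omega_C(c),$$
and the right hand side is a positive constant times $|D(t^jc)|^{-\eta}$.
\end{proof}

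For example, Remark \ref{oss:split} gives $\eta=1/12$ for symmetric matrices of size $3$, and shows that $\eta$ tends to $1/4$ as the size grows.

\section{The singularities of the fibers}
In this section we go back to the complex numbers. We treat $\p$ first and then $G/K$.

Denote by $J_mZ$ the $m$-th jet scheme of $Z$. We use two theorems of Musta\c t\u a. A variety which is a local complete intersection has rational singularities if and only if all its jet schemes are irreducible \cite{M1}. For a closed subscheme $Z$ of a smooth variety $V$ one has \cite{M2}
\begin{equation}\label{eq:jets}
\lct(V,Z)=\min_{m\geq0}\frac{\codim(J_mZ,J_mV)}{m+1}.
\end{equation}
We call an equidimensional local complete intersection $Z\subset V$, normal or not, \emph{log canonical} if $\lct(V,Z)=\codim Z$. By \eqref{eq:jets} this means that $\dim J_mZ=(m+1)\dim Z$ for all $m$. Like normality and rationality of singularities, this property can be checked on a smooth cover.

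\subsection{The infinitesimal case}

\begin{teo}\label{teo:rat}
The following are equivalent.
\begin{enumerate}[\indent i)]
\item $m_s\geq2$ for all $s\in\Refl$.
\item All fibers of $\pi$ have rational singularities.
\item All jet schemes of $\Nil$ are irreducible.
\item $\Nil$ is normal.
\end{enumerate}
\end{teo}
\begin{proof}
Assume i). It passes to descendants, so by Lemma \ref{lem:descent} iii) we only need to prove ii) for $\Nil$. We argue near $e\in\Nil$ by descending induction on $\dim Ke$. By Lemma \ref{lem:slice} we may replace $\Nil$ by $Z=S\cap\Nil$. This is a reduced complete intersection, and $Z\smallsetminus\{e\}$ has rational singularities. If $Ke$ is open in $\Nil$ there is nothing to prove.

Otherwise $R=\C[Z]$ is a positively graded Cohen--Macaulay ring of positive dimension. Its $a$-invariant, the top degree of its top local cohomology at the vertex, is
$$\sum_i2d_i-\sum_jw_j=2d-2\lambda(e).$$
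This is negative by Proposition \ref{prp:strict}. The ring $R$ is normal. Indeed the quotient of the normalization by $R$ has nonnegative degrees and embeds in $H^1_{\mathfrak m}(R)$, where $\mathfrak m$ is the ideal of $e$, and this module has only negative degrees. By the theorem of Flenner and Watanabe \cite{Fl,Wa}, a normal graded Cohen--Macaulay ring with negative $a$-invariant and rational singularities outside the vertex has rational singularities. This proves ii).

The cone $\Nil$ is connected, so ii) implies iii) and iii) implies iv) by \cite{M1}.

Assume iv). Since $\pi$ is flat, the set of points at which the fibers are normal is open. It contains $0$ and is stable under dilations, so it is all of $\p$. If $m_s=1$, the descendant with $W'=\{1,s\}$ is a plane, and its nilpotent cone is a pair of lines. By Lemma \ref{lem:descent} iii) this gives a fiber which is not normal. Hence i) holds.
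\end{proof}

\begin{teo}\label{teo:lc}
The following are equivalent.
\begin{enumerate}[\indent i)]
\item The reflections with $m_s=1$ commute.
\item $\Nil$ is log canonical.
\item The maps $J_m\pi$ are flat for all $m$.
\item All fibers of $\pi$ are log canonical.
\end{enumerate}
\end{teo}
\begin{proof}
Assume i), so that $\eta=0$, and let $U$ be a ball in $\p$. By Theorem \ref{teo:orb} the compactly supported function $\Omega_U$ lies in $L^q(\C^\ell)$ for every finite $q$. By H\"older's inequality
$$\int_U\|\pi(x)\|^{-2z}dx=\int_{\C^\ell}\Omega_U(c)\,\|c\|^{-2z}dc$$
is finite for $z<\ell$. Thus $\lct(\p,\Nil)=\ell$, which is ii).

The map $J_m\pi$ is given by $\ell(m+1)$ homogeneous polynomials whose zero scheme is $J_m\Nil$. Under ii) they form a regular sequence, and iii) follows. The jet schemes of the fibers of $\pi$ are fibers of $J_m\pi$, so iii) implies iv).

Assume iv) and take a descendant $\p'$. By Lemma \ref{lem:descent} iii) the cone $\Nil'$ is log canonical, so the maps $J_m\pi'$ are flat. Let $Z\subset\p'$ be the scheme defined by the ideal in \eqref{eq:lct} for $\p'$. Its $m$-jets are those along which each $f_i'$ vanishes to order at least $(m+1)d_i'/n'$. They form the inverse image under $J_m\pi'$ of a linear space of codimension at least $(m+1)d'/n'$. By \eqref{eq:jets} we get $\lambda'\geq d'$, and Lemma \ref{lem:mu} iii) gives i).
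\end{proof}

\begin{oss}\label{oss:list}
By the tables in \cite{Hel}, the irreducible pairs fall into three classes.

1) The cone $\Nil$ has rational singularities for the adjoint representations and for
\begin{gather*}
(\mathfrak{sl}_{2k},\mathfrak{sp}_{2k}),\quad
(\mathfrak{sp}_{2j+2k},\mathfrak{sp}_{2j}\oplus\mathfrak{sp}_{2k}),\quad
(\mathfrak{so}_{k+1},\mathfrak{so}_k)\ (k\geq3),\quad
(E_6,F_4),\quad(F_4,B_4),\\
(\mathfrak{sl}_{j+k},\mathfrak s(\mathfrak{gl}_j\oplus\mathfrak{gl}_k))\ (j\neq k),\quad
(\mathfrak{so}_{4k+2},\mathfrak{gl}_{2k+1}),\quad(E_6,D_5\oplus\C).
\end{gather*}

2) It is log canonical and not normal for the Hermitian pairs of tube type, with the exception of $(\mathfrak{sp}_{2k},\mathfrak{gl}_k)$ for $k\geq2$.

3) In all the other cases it is not log canonical, and $\eta>0$.
\end{oss}

\subsection{The quotient of a symmetric variety}

\begin{teo}\label{teo:group}
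Consider the fibers of the quotient map $G/K\to K\backslash\!\backslash G/K$.
\begin{enumerate}[\indent i)]
\item They all have rational singularities if and only if they are all normal, and this happens if and only if $m_\alpha\geq2$ for every $\alpha\in\Sigma$.
\item They are all log canonical if and only if any two nonproportional roots of multiplicity one are orthogonal.
\end{enumerate}
\end{teo}
\begin{proof}
Let $A$ be the torus with Lie algebra $\ga$. By Richardson \cite{Ri} the closed $K$ orbits are those of the points $aK$ with $a\in A$. The centralizer $G_a$ of $a^2$ is $\sigma$ stable, and it is connected because $G$ is simply connected. The stabilizer of $aK$ is $G_a^\sigma$, and the slice representation is $\p\cap\operatorname{Lie}G_a$ (see \cite[\S 7.2]{AG}). On this space $G_a^\sigma$ has the same invariants as its identity component \cite{KR}.

By Luna's slice theorem \cite{Lu} the fiber through $aK$ is therefore a homogeneous bundle over the closed orbit, whose fiber is the nilpotent cone of $(G_a,\sigma)$. The restricted root system of this pair is $\Sigma_a=\{\alpha:\alpha(a^2)=1\}$, with the multiplicities $m_\alpha$. So the conditions in i) and ii) are sufficient by Theorems \ref{teo:rat} and \ref{teo:lc}.

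For the converse recall from \cite{Hel} that in a nonreduced component of $\Sigma$ only the divisible roots can have multiplicity one. Let $m_\alpha=1$. Choose $a^2$ generic subject to $(\alpha/2)(a^2)=-1$ if $\alpha/2$ is a root, and generic in the identity component of $\ker\alpha$ otherwise. Then $\Sigma_a=\{\pm\alpha\}$, and the fiber is not normal. Finally, two roots of multiplicity one which are neither proportional nor orthogonal lie in a reduced component. They give two elements of $\Refl_1$ which do not commute, so the fiber with $a=1$ is not log canonical.
\end{proof}

Thus for $G/K$ the classes of Remark \ref{oss:list} are unchanged, except that the three Hermitian families on the second line of 1) move to class 2).

\end{document}
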